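\documentclass{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,geometry,lmodern,mathrsfs,parskip,enumerate}
\usepackage[colorlinks]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}{Remark}

\renewcommand{\P}{\mathbb{P}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\G}{\mathscr{G}}
\newcommand{\V}{\mathscr{V}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\gd}{\operatorname{d}}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\eps}{\varepsilon}

\title{\scshape Heavy-tailed Boolean models have no bi-infinite geodesics in any dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent We consider the supercritical Poisson Boolean model on $\R^d$, $d\geq2$, whose radii have a polynomial tail with any exponent larger than $d$. In this regime the chemical distance grows linearly. We prove that the graph almost surely contains no bi-infinite geodesic. To our knowledge, this is the first unconditional result of this kind for a linearly growing random metric in dimension three or higher. Along the way, we show that the chemical distance is asymptotically a multiple of the Euclidean distance throughout the supercritical phase. The proof builds on a conditional argument of Alexander [Electron.\ J.\ Probab.\ (2023)]. We replace its unproven hypotheses by estimates for a fluctuation exponent whose value need not be known.

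\smallskip
\noindent{\footnotesize\textbf{AMS-MSC 2020}: Primary: 60K35; Secondary: 60D05, 05C80}
\end{abstract}

\section{Introduction and statement of results}

In supercritical percolation with short edges, the graph distance, or \emph{chemical distance}, grows linearly in the Euclidean distance~\cite{AP}. Long edges do not speed this up as long as they are rare. Berger~\cite{Berger} showed this for long-range percolation, and L\"uchtrath~\cite{L} for a wide class of spatial graphs. That class includes the Boolean model with power-law radii, for which Hirsch~\cite{Hirsch} had conjectured the result. These are lower bounds, and~\cite{L} asks for matching upper bounds down to the critical intensity.

In the linear regime the chemical distance is a random perturbation of a norm, and one would like to know which features of Euclidean geometry survive. The best known question of this type is whether straight lines do. A \emph{bigeodesic} is a doubly infinite path $(v_i)_{i\in\Z}$ with $\gd(v_i,v_j)=|i-j|$ for all $i,j$. The question of their existence in first-passage percolation is attributed to Furstenberg, see~\cite{Kesten86,ADH}. In the plane, bigeodesics with prescribed directions were excluded under various assumptions in~\cite{LN,HN,DH,AH}. All bigeodesics, apart from the trivial ones, were excluded in exponential last-passage percolation~\cite{BHS,BBS}, and a recent preprint settles the problem for planar first-passage percolation~\cite{OpenAI}. Much less is known for $d\geq 3$. Alexander~\cite{Alex23} excluded bigeodesics in every dimension under three unproven hypotheses: curvature of the limit shape, regular power-law growth of the standard deviation, and exponential concentration on the scale of the standard deviation. We are not aware of an unconditional result.

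This paper gives one for the heavy-tailed Boolean model, in all dimensions and for all tail exponents of the linear regime.

\paragraph{Framework.}
Let $d\geq2$ and let $\V$ be a Poisson process on $\R^d$ of intensity $\lambda$. Its points $v$ carry independent radii $R_v$, distributed as $R$. Fix a symmetric measurable function $h$ with $s\vee t\leq h(s,t)\leq s+t$. The graph $\G$ has vertex set $\V$, and $u\sim v$ if $|u-v|\leq h(R_u,R_v)$. We write $\gd$ for its graph distance and $\G_r$ for the subgraph induced by the vertices of radius at most $r$. Paths are self-avoiding. The Euclidean ball of radius $s$ around $x$ is $B(x,s)$, and $B(s)=B(0,s)$.

Events indexed by a real parameter $n$ hold \emph{with overwhelming probability} (w.o.p.) if their complements have probability $O(n^{-p})$ for every $p$. This notion is stable under union bounds over polynomially many events, and under replacing $n$ by a fixed positive power of $n$. We assume the following throughout.
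\begin{description}
\item[(G1)] There are $d<\alpha\leq\alpha'<\infty$ and $c,C>0$ such that $cr^{-\alpha'}\leq\P(R>r)\leq Cr^{-\alpha}$ for $r\geq1$.
\item[(G2)] There is $R_0$ such that, w.o.p., $B(n)$ contains a vertex of an infinite component of $\G_{R_0}$.
\end{description}
By (G1), $\G$ is locally finite. Assumption (G2) expresses supercriticality. We check in Section~\ref{sec:examples} that it holds for every $\lambda>\lambda_c$ in the classical model, where two vertices are adjacent when their balls intersect.

\paragraph{Main result.}

\begin{theorem}[No bigeodesics]\label{thm:main}
Let $d\geq2$ and assume (G1) and (G2). Then, almost surely, $\G$ contains no bigeodesic. In particular, this holds for the classical Boolean model with radii satisfying (G1) and any $\lambda>\lambda_c$.
\end{theorem}

The theorem covers all bigeodesics at once. No direction is prescribed, and no rule is imposed to choose between geodesics of equal length. By K\H{o}nig's lemma, it says equivalently that every vertex $v$ has a finite $n(v)$ such that no geodesic through $v$ has both endpoints outside $B(v,n(v))$. Hence the probability that some geodesic between two far away vertices visits a fixed bounded set tends to zero. This answers the midpoint problem of~\cite{BKS} for our model.

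The proof rests on a description of the fluctuations of the chemical distance. We will see that the infinite component is unique. Let $q(x)$ be its vertex closest to $x\in\R^d$, and put
\[
D(x,y)=\gd(q(x),q(y)),\qquad D_n=D(0,ne_1).
\]

\begin{theorem}[Time constant and fluctuation exponent]\label{thm:exp}
Assume (G1) and (G2). There are $\mu\in(0,\infty)$ and $a\in(0,1)$ such that $D_n/n\to\mu$ in $L^2$ and the following hold for all $\eps>0$ and $C\geq1$.
\begin{enumerate}[(a)]
\item W.o.p., $D(x,y)\leq\mu|x-y|+n^{a+\eps}$ for all $x,y\in B(n^C)$ with $|x-y|\leq Cn$.
\item W.o.p., every path in $\G_{n^a}$ from a vertex $u\in B(n^C)$ to a vertex $u'$ with $j\leq Cn$ edges satisfies $\mu|u-u'|\leq j+n^{a+\eps}$.
\item $\P(D_m>\mu m+m^{a-\eps})\geq m^{-\eps}$ for an unbounded set of $m$.
\item $\P(R>r)\leq r^{-\beta+\eps}$ for large $r$, where $\beta=\frac{d+1}{2a}+\frac{d-1}2$. In particular, $a\geq\frac{d+1}{2\alpha'-d+1}$.
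\end{enumerate}
\end{theorem}

Part (a) gives the upper bound asked for in~\cite{L} for the classical model. The lower bound on $a$ in (d) is the value predicted by the Flory argument for heavy-tailed disorder~\cite{BBP}.

The two theorems are linked as follows. By (a) and (b), a geodesic of length $n$ without large balls stays in a tube of width about $n^{(1+a)/2}$. About $n^{(1-a)(d-1)}$ such tubes suffice for all geodesics in $B(n)$. By (c), the pieces of a long geodesic are shorter than one can count on between fixed points, so the BK inequality leaves room for only a few geodesics in each tube. By (d), each tube also meets only a few large balls. Hence about $n^{d-(d-1)a}$ vertices of $B(n)$ lie in the middle of long geodesics, which is a vanishing fraction.

The counting of tubes goes back to a heuristic of Newman, see~\cite{ADH}. The use of fast pieces, the BK inequality and vertices shared by many geodesics is due to Alexander~\cite{Alex23}. Bootstrapping of tail bounds, as in Theorem~\ref{thm:exp}, was developed for planar models in~\cite{GH,BSS}. Our main point is that a single exponent, defined through the upper tail, has all four properties (a)--(d), and that these suffice.

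\begin{remark}
The lower bound in (G1) is used to glue clusters in Lemma~\ref{lem:local}, to insert a vertex in the proof of Theorem~\ref{thm:main}, and, most importantly, to show $a>0$. The exponent $\alpha'$ may be arbitrarily large, but we do not treat bounded radii. Rotation invariance is essential for our proof, so lattice models are not covered either.
\end{remark}

\section{Examples}\label{sec:examples}

\paragraph{The classical Boolean model.}
Here $h(s,t)=s+t$. Let $\lambda_c$ be its critical intensity, and let $\lambda>\lambda_c$. Dembin and Tassion~\cite[Thm.~1.2]{DT} proved, assuming only $\E R^d<\infty$, that there is $R_0$ such that the balls with radius at most $R_0$ and centre in the slab $\R^2\times[-R_0,R_0]^{d-2}$ are supercritical at intensity $\lambda$.

Let $d\geq3$. With positive probability, $B(2R_0)$ contains a vertex of an infinite component within this slab. The ball $B(n)$ offers order $n$ independent trials of this kind in disjoint parallel slabs, which gives (G2).

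Let $d=2$. Then $\G_{R_0}$ is supercritical, so by~\cite[Thm.~1.1]{ATT} its balls cross a $3s\times s$ rectangle lengthwise with probability tending to one as $s\to\infty$. Call a bond of $2s\Z^2$ open if the $3s\times s$ rectangle around it is crossed lengthwise and both end squares are crossed in the other direction. This bond percolation is finitely dependent, with range bounded uniformly in large $s$, and the crossings of adjacent open bonds are connected. For large $s$, Peierls' argument gives (G2).

\paragraph{The scale-free Gilbert graph.}
The version of the model in~\cite{Hirsch,L} has $h(s,t)=s\vee t$ and Pareto radii with tail exponent $\alpha>d$. Since $s\vee t\geq(s+t)/2$, it contains the classical model with halved radii, whose critical intensity is $2^d\lambda_c$. Hence Theorems~\ref{thm:main} and~\ref{thm:exp} apply for every $\alpha>d$ and $\lambda>2^d\lambda_c$. For this rule we have not verified (G2) in the remaining part of the supercritical phase.

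\section{Proof of Theorem~\ref{thm:main}}\label{sec:main}

In this section we deduce Theorem~\ref{thm:main} from Theorem~\ref{thm:exp} and the following lemma. Both are proved in Section~\ref{sec:aux}.

\begin{lemma}[Local connectivity]\label{lem:local}
Almost surely, $\G$ has exactly one infinite component. For all $\eps>0$ and $C\geq1$, w.o.p., all points $x,y\in B(n^C)$ and all vertices $u,v\in B(n^C)$ satisfy
\[
|q(x)-x|\leq n^\eps,\qquad D(x,y)\leq n^\eps(1+|x-y|),\qquad D(u,v)\leq\gd(u,v)+n^\eps .
\]
\end{lemma}

We use the BK inequality for marked Poisson processes~\cite{vdB} in the following form. Let $\A$ be an increasing event that depends only on the vertices located in a bounded set. Say that $\A$ \emph{occurs $k$ times disjointly} if $\V$ has $k$ disjoint subsets that each belong to $\A$. This has probability at most $\P(\A)^k$.

Geodesics in $\G$ are not unique, so we first break ties. Give the vertices independent uniform labels. There are finitely many geodesics between two vertices, and they have different vertex sets. Hence exactly one of them has the smallest sum of labels, and we call it \emph{canonical}. Subpaths of canonical geodesics are canonical. Therefore:
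\begin{equation}\label{eq:unique}
\begin{gathered}
\text{if a canonical geodesic contains two vertices of another one,}\\
\text{then it contains the whole section between them.}
\end{gathered}
\end{equation}
A vertex $o$ of the infinite component is \emph{$n$-central} if it lies on a canonical geodesic with both endpoints outside $B(o,n)$. Let $\varrho(n)$ be the expected number of $n$-central vertices per unit volume. It is non-increasing in $n$.

\begin{prop}\label{prop:central}
We have $\displaystyle\liminf_{n\to\infty}\frac{\log\varrho(n)}{\log n}\leq-(d-1)a$.
\end{prop}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
By Proposition~\ref{prop:central}, almost surely no vertex is $n$-central for all $n$. Suppose that a bigeodesic exists with positive probability. Then, for some $s$, with positive probability there is a bigeodesic $(v_i)$ with $v_{-2},v_2\in B(s)$. Insert a vertex $o\in B(s)$ with $R_o>2s$. It is adjacent to $v_{-2}$ and $v_2$. For $i\geq2$, the distance from $v_{-i}$ to $v_i$ is now at most $2i-2$, whereas every path avoiding $o$ has at least $2i$ edges. So the canonical geodesic from $v_{-i}$ to $v_i$ passes through $o$, and $o$ is $n$-central for all $n$. Since $\P(R>2s)>0$, Mecke's equation~\cite{LP} shows that the expected number of such vertices is positive. This is a contradiction.
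\end{proof}

We turn to Proposition~\ref{prop:central}. After dilating space we may assume $\mu=1$. Fix a small $\eps>0$ and put $\kappa=10\eps/(a(1-a))$. Constants in $O(\eps)$ depend only on $a$ and $d$. Let $m\to\infty$ along the set given by Theorem~\ref{thm:exp}(c), and define
\begin{gather*}
\theta=m^{a-\eps},\qquad J=\lceil m^{2\eps}\rceil,\qquad \ell=m^{1-\kappa},\qquad n=m^{1+\kappa},\\
r=\ell^a,\qquad \delta=\ell^{(1+a)/2},\qquad W=n^{(1+a)/2+2\eps}.
\end{gather*}
Since $\kappa a\geq10\eps$ and $\kappa(1-a)\geq10\eps$, and since $a<1$, we have for small $\eps$
\begin{equation}\label{eq:scales}
J\ell^{a+\eps}=o(\theta),\qquad \frac{W^2}n\cdot\frac mn=o(\theta),\qquad \frac{W^2}m=o(\ell),\qquad r\leq\delta\leq W=o(\ell).
\end{equation}
By Theorem~\ref{thm:exp} and Lemma~\ref{lem:local}, the following hold w.o.p.\ inside $B(10n)$, for both $s=\ell$ and $s=n$.
\begin{description}
\item[(U)] $D(x,y)\leq|x-y|+s^{a+\eps}$ whenever $|x-y|\leq10s$.
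\item[(L)] The endpoints of a path in $\G_r$ with $j\leq10s$ edges are at distance at most $j+s^{a+\eps}$.
\item[(C)] $D(u,v)\leq\gd(u,v)+\ell^{a+\eps}$ for all vertices $u,v$.
\end{description}

A \emph{broken path} is a finite sequence of distinct points of $\R^d$ in which each step is either an edge of $\G$ or is declared to be a \emph{gap}. In this section, its \emph{cost} is the number of edges plus the total Euclidean length of the gaps. Let $x,y\in B(4n)$ with $m-\ell\leq|x-y|\leq m$. We write $\A(x,y)$ for the event that there is a broken path from $x$ to $y$ inside $B(4n)$ that has at most $J+1$ gaps, each of length at most $2\ell$, and cost at most $|x-y|+\theta/2$. This event is increasing, and the endpoints of the edges of the broken path witness it.

\begin{lemma}\label{lem:bk}
For large $m$, the probability that $\A(x,y)$ occurs $J$ times disjointly is at most $\exp(-m^\eps/2)$.
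\end{lemma}

\begin{proof}
Let $y'$ be the point at distance $m$ from $x$ on the ray from $x$ through $y$. On $\A(x,y)$, append the gap from $y$ to $y'$. Apply (U) with $s=\ell$ to every gap, and (C) to every maximal run of edges. By~\eqref{eq:scales} we obtain
\[
D(x,y')\leq m+\theta/2+2(J+2)\ell^{a+\eps}\leq m+\theta .
\]
The variable $D(x,y')$ has the law of $D_m$. By the choice of $m$, it follows that $\P(\A(x,y))\leq1-m^{-\eps}/2$. The BK inequality gives the claim.
\end{proof}

Choose a $W/2$-net of the sphere $\partial B(6n)$ with $O((n/W)^{d-1})$ points. A \emph{tube} is the set of points of $B(3n)$ within distance $W$ of a line through two points of the net. The number of tubes is
\begin{equation}\label{eq:tubes}
O\big((n/W)^{2(d-1)}\big)=O\big(n^{(1-a)(d-1)}\big).
\end{equation}
For every segment in $B(3n)$, some tube contains all points of $B(3n)$ within distance $W/2$ of it.

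A \emph{long arm} is a canonical geodesic in the infinite component whose vertices have radius at most $r$ and whose endpoints are at distance between $n$ and $2n$. Its \emph{checkpoints} are its two endpoints and every $\lfloor\ell\rfloor$-th vertex, counted from one fixed end. They cut the arm into \emph{blocks} of at most $\ell$ edges. By (U), a long arm in a tube has at most $4n/\ell$ checkpoints. Two long arms are \emph{separated} if neither contains a checkpoint of the other. Disjoint arms are separated, but separated arms may intersect.

\begin{lemma}\label{lem:arms}
There is $M=m^{O(\eps)}$ such that, w.o.p., no tube contains $M$ pairwise separated long arms.
\end{lemma}

\begin{proof}
Assume (U) and (L). Fix a tube, and use coordinates in which its axis is the first coordinate axis. We repeatedly use that $|z|\leq z_1+|z^\perp|^2/(2z_1)$ for $z=(z_1,z^\perp)$ with $z_1>0$.

We first find a fast piece in each long arm of the tube. Orient the arm so that its first coordinate increases from start to end; the increase is at least $0.9n$. Put $L=m-\ell/2$. For each multiple $iL$ between the first coordinates of the two endpoints, let $u_i$ be the first vertex of the arm with first coordinate at least $iL$. This coordinate is at most $iL+2r$. The $u_i$ delimit at least $n/(2m)$ consecutive pieces, which together form a geodesic of longitudinal extent at least $n/3$. By (U), its number of edges exceeds this extent by $O(W^2/n)$ at most. By~\eqref{eq:scales}, there is thus a piece, from $u_i$ to $u_{i+1}$ say, with at most $(u_{i+1}-u_i)_1+\theta/8$ edges.

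Choose points $x$ and $y$ with
\[
x_1=iL-\ell/8,\qquad y_1=(i+1)L+\ell/8,\qquad x^\perp,y^\perp\in\delta\Z^{d-1},
\]
where $x^\perp$ is closest to $u_i^\perp$ and $y^\perp$ is closest to $u_{i+1}^\perp$. Then $m-\ell\leq|x-y|\leq m$ by~\eqref{eq:scales}. Join $x$ and $y$ to the piece by two gaps. This gives a broken path from $x$ to $y$ of cost at most
\[
(y-x)_1+\theta/8+O(\delta^2/\ell)\leq|x-y|+\theta/4 .
\]
The pair $(x,y)$ belongs to a deterministic set of size at most $\Pi=O\big((n/m)(W/\delta)^{2(d-1)}\big)$, which is $m^{O(\eps)}$.

Put $M=\lceil\Pi\rceil J$, and suppose that the tube contains $M$ pairwise separated long arms. Then $J$ of them lead to the same pair $(x,y)$. Let $\pi$ be one of these $J$ arms. By~\eqref{eq:unique}, each of the other $J-1$ arms meets $\pi$ in a subpath, if at all. This subpath contains no checkpoint of $\pi$, so it lies in the interior of a single block. For each such block, replace its part within the fast piece of $\pi$ by a gap. By (L) with $s=\ell$, each new gap has length at most $2\ell$ and raises the cost by at most $\ell^{a+\eps}$. By~\eqref{eq:scales}, the resulting broken path witnesses $\A(x,y)$. None of its edges has an endpoint on one of the other $J-1$ arms. Hence $\A(x,y)$ occurs $J$ times disjointly. Lemma~\ref{lem:bk} and a union bound over tubes and pairs $(x,y)$ conclude the proof.
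\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:central}]
Call a vertex \emph{big} if its radius exceeds $r$, and \emph{small} otherwise. Say that a big vertex $v$ is \emph{near} a tube if it is within distance $2R_v$ of it. Note that $\beta>d$ because $a<1$, and that $a\beta=1+(d-1)(1+a)/2$. By Theorem~\ref{thm:exp}(d), the number of big vertices near a given tube is Poisson with mean at most
\[
CnW^{d-1}\,\E\big[(R/r)^d;R>r\big]\leq C'nW^{d-1}r^{-\beta+\eps}\leq m^{O(\eps)}.
\]
So there is $H=m^{O(\eps)}$ such that, w.o.p., every tube has at most $H$ big vertices near it. We work on this event, and assume also (U), (L) and the conclusion of Lemma~\ref{lem:arms}.

Let $o\in B(n)$ be small and $n$-central, and fix a canonical geodesic that shows this. Follow it from $o$ in each direction up to the first vertex that is big or lies outside $B(o,n)$. We obtain a \emph{left arm} and a \emph{right arm}, whose union we call $\pi_o$. Each arm either ends in a big vertex or is a long arm.

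The small vertices of $\pi_o$ form a geodesic in $B(3n)$. Let $u,u'$ be its endpoints. By (U) it has at most $|u-u'|+n^{a+\eps}\leq4n$ edges. By (L), each of its vertices $v$ therefore satisfies
\[
|u-v|+|v-u'|\leq|u-u'|+3n^{a+\eps},
\]
and so lies within distance $W/2$ of the segment $[u,u']$. Thus all small vertices of $\pi_o$ lie in one tube, to which we assign $o$. The big ends of $\pi_o$ are near this tube.

Fix a tube and let $S$ be the set of vertices assigned to it. Each $\pi_o$ has at most $5n$ vertices. We can therefore greedily select $o_1,\dots,o_N\in S$, with $N\geq|S|/(5n)$, such that $o_j\notin\pi_{o_i}$ whenever $i<j$. Then
\begin{equation}\label{eq:sides}
\text{no two selected paths meet both in their left arms and in their right arms.}
\end{equation}
Indeed, if this happened for $i<j$, then~\eqref{eq:unique} would give $o_j\in\pi_{o_i}$. We count the selected paths according to their ends.

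\emph{Two big ends.} By~\eqref{eq:sides}, there are at most $H^2$ such paths.

\emph{One big end.} Paths with the same big left end have pairwise disjoint right arms by~\eqref{eq:sides}. These are long arms, so there are fewer than $M$ of them. The same holds with left and right exchanged. This case contributes at most $2HM$ paths.

\emph{Two long arms.} Let $N'$ be the number of such paths. By the same reasoning, every vertex lies on fewer than $M$ of their left arms. Each left arm has at most $4n/\ell$ checkpoints, so at most $4N'Mn/\ell$ pairs of left arms are not separated. By Tur\'an's theorem, there are at least $N'/(1+8Mn/\ell)$ pairwise separated left arms. Lemma~\ref{lem:arms} gives $N'\leq M(1+8Mn/\ell)$.

Altogether $N\leq m^{O(\eps)}$, and so $|S|\leq n^{1+O(\eps)}$. By~\eqref{eq:tubes}, w.o.p.\ the ball $B(n)$ contains at most $n^{d-(d-1)a+O(\eps)}$ small $n$-central vertices. By the Cauchy--Schwarz inequality, the exceptional event contributes $o(1)$ to their expected number. Big vertices have intensity $\lambda\P(R>r)\leq n^{-a\beta+O(\eps)}$, and $a\beta\geq(d-1)a$. Hence $\varrho(n)\leq n^{-(d-1)a+O(\eps)}$ along an unbounded set of $n$. Since $\eps$ was arbitrary, the proposition follows.
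\end{proof}

\section{Proof of auxiliary results}\label{sec:aux}

We no longer assume $\mu=1$. We begin with Lemma~\ref{lem:local}. Its proof adapts the halving argument of Benjamini and Tassion~\cite{BT}, with the large balls playing the role of the sprinkling.

\begin{proof}[Proof of Lemma~\ref{lem:local}]
The \emph{backbone} is the union of the infinite components of $\G_{R_0}$. Let $m$ be large and $\rho=m^{1/(2\alpha')}$. Consider the subgraph of $\G_\rho$ induced on $B(4m)$, and call a component of it \emph{outgoing} if it has a vertex outside $B(3m)$. We claim that, w.o.p.\ in $m$:
\begin{enumerate}[(i)]
\item $B(4m)$ contains at most $m^{d+1}$ vertices;
\item every ball of radius $\rho$ centred in $B(4m)$ contains a backbone vertex;
\item all outgoing components that meet $B(2m)$ are connected to each other in $\G$ within $B(4m)$.
\end{enumerate}
Part (i) is a Poisson tail bound, and (ii) follows from (G2). For (iii), condition on $\G_\rho$. We may assume (ii), and that there are at most $m^{d+1}$ outgoing components. Put $I=\lceil\log_2m^{d+1}\rceil$ and $m_i=3m-im/I$. In step $i+1$ we add the vertices of radius larger than $2\rho$ located in the shell $B(m_i)\setminus B(m_{i+1})$. After $i$ steps, group the outgoing components into classes according to whether they are now connected. A class \emph{meets} a ball if one of its outgoing components does. Let $U_i$ be the number of classes meeting $B(m_i)$ after $i$ steps.

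Suppose that at least two of these classes meet $B(m_{i+1})$, and fix one of them. Take a centred sphere in the shell, at distance at least $2\rho$ from its boundary. By (ii), the sphere is covered by two closed sets: the points within distance $\rho$ of the fixed class, and the points within distance $\rho$ of another class. Both sets are non-empty, since edges of $\G_\rho$ have length at most $2\rho$. The sphere is connected, so they share a point $z$. Any vertex in $B(z,\rho)$ of radius larger than $2\rho$ merges the fixed class with another class that meets $B(m_i)$. Such a vertex exists with probability at least $c\rho^{d-\alpha'}$. Spheres spaced $3\rho$ apart give at least $m/(4\rho I)$ independent trials. So all trials fail with probability at most $\exp(-m^{1/3})$. A union bound over classes and steps shows that, w.o.p., $U_{i+1}\leq\max\{1,U_i/2\}$ for all $i<I$. Thus $U_I\leq1$, which is (iii).

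Now let $m=n^{\eps/(d+6)}$, and assume (i)--(iii) around every point of $\Z^d\cap B(2n^C)$. Backbone vertices within distance $m$ of each other are then joined by at most $m^{d+1}$ edges. Following a segment, we get $\gd(u,v)\leq m^{d+1}(1+|u-v|)$ for backbone vertices $u,v\in B(\frac32n^C)$.

Let $u\in B(\frac43n^C)$ be a vertex whose component has diameter at least $10m$, and let $z$ be the closest lattice point. Take a path from $u$ that leaves $B(z,3m)$, and stop it at the first vertex $v$ that lies outside $B(z,3m)$ or has $R_v>\rho$. If $R_v\leq\rho$, then (iii) connects $u$ to a backbone vertex within $B(z,4m)$. If $R_v>\rho$, let $u'$ be the predecessor of $v$, or $u'=v$ if $v=u$. Since $|v-u'|\leq R_v+\rho$, the ball $B(v,R_v)$ contains a ball of radius $\rho$ centred within distance $2\rho$ of $u'$. By (ii), $v$ is adjacent to a backbone vertex in $B(z,4m)$. In both cases, $u$ is at most $m^{d+1}+1$ steps away from a backbone vertex in $B(u,5m)$.

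Consequently, any two such vertices $u,v$ satisfy $\gd(u,v)\leq m^{d+3}(1+|u-v|)$. Letting $n\to\infty$ shows that the infinite component is unique. Together with (ii), this also gives the first two inequalities of the lemma, the second with $m^{d+4}$ in place of $n^\eps$. For the third, let $u$ and $v$ be connected. If their component has diameter at least $10m$, it is the infinite one and $D(u,v)=\gd(u,v)$. Otherwise $D(u,v)\leq m^{d+4}(1+10m)\leq n^\eps$.
\end{proof}

Applying the lemma at all scales beyond $n$ shows that
\begin{equation}\label{eq:moments}
\E D_n^p=O\big((1+n)^{p+\eps}\big)\qquad\text{for all }p\geq1,\ \eps>0 .
\end{equation}

Next we bound the Euclidean length of paths, by a greedy path estimate in the spirit of~\cite{GM08}. Put $b=(\alpha-d)/(2(\alpha+d))$.

\begin{lemma}\label{lem:greedy}
There is $r_0\geq1$ such that the following hold.
\begin{enumerate}[(i)]
\item Let $\eps>0$, $C\geq1$ and $r=r(n)\in[r_0,n]$. W.o.p., every broken path that starts in $B(n^C)$, has $j$ edges, all in $\G_r$, and gaps of total length $g$, has Euclidean length at most $4r_0j+2g+rn^\eps$.
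\item With probability $1-O(n^{-b})$, every path that starts in $B(n)$ and has $j\leq n^{1+b/2}$ edges lies in $\G_{n^{1-b}}$ and has Euclidean length at most $4r_0j+n^{1-b/2}$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) By prepending a short gap and taking a union bound over lattice points, it suffices to consider broken paths from $0$. For $i\geq0$ let $s_i=2^ir_0$ and $w_i=c\,2^{-i(\alpha-d)/(2d)}$, where $c$ is such that $\sum_iw_i=1/2$. Define
\[
Z_i=\sup\Big\{8s_ik-w_i\sum_{t=1}^k|v_t-v_{t-1}|\Big\},
\]
where $v_0=0$ and the supremum is over $k\geq0$ and distinct vertices $v_1,\dots,v_k$ with radii in $(s_i,2s_i]$. By Mecke's equation,
\[
\E e^{Z_i/s_i}\leq\sum_{k\geq0}\Big(e^8\lambda\P(R>s_i)\int_{\R^d}e^{-w_i|z|/s_i}\,\mathrm dz\Big)^k\leq\sum_{k\geq0}\big(C's_i^{d-\alpha}w_i^{-d}\big)^k\leq2,
\]
provided $r_0$ is large. Hence, w.o.p., $\sum_{i:s_i<r}Z_i\leq2r\log^2n$.

An edge is no longer than twice the larger radius of its endpoints, and each vertex is incident to at most two edges of the broken path. Let $k_i$ be the number of its vertices with radius in $(s_i,2s_i]$. Then its Euclidean length $\Lambda$ satisfies
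\[
\Lambda\leq g+2r_0j+\sum_{i:s_i<r}8s_ik_i\leq g+2r_0j+\Lambda/2+\sum_{i:s_i<r}Z_i .
\]

(ii) Put $r=n^{1-b}$. By (i), such a path stays in $B(n^{1+b})$ until it first meets a vertex $v$ with $R_v>r$. This vertex would lie within distance $2R_v$ of $B(n^{1+b})$. The expected number of vertices with these two properties is $O(n^{(1+b)d}r^{-\alpha})=O(n^{-(\alpha-d)/2})=O(n^{-b})$. If there is none, (i) applies to the whole path.
\end{proof}

The function $f(n)=\E D_n$ is subadditive and locally bounded. Therefore
\[
\mu:=\lim_{n\to\infty}f(n)/n=\inf_{n>0}f(n)/n<\infty .
\]
By Lemmas~\ref{lem:local} and~\ref{lem:greedy}(ii), $D_n\geq n/(5r_0)$ with probability tending to one, so $\mu>0$. From $f(n)\geq\mu n$ and~\eqref{eq:moments} we conclude:
\begin{equation}\label{eq:nogain}
\text{there is no unbounded set of $n$ along which }D_n\leq\mu n-1\text{ holds w.o.p.}
\end{equation}

The next lemma is a crude form of the estimates of Kesten~\cite{Kesten93} and Alexander~\cite{Alex97}; see also~\cite{HN}. The auxiliary distance in its proof is a variant of the one in~\cite{GM10}.

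\begin{lemma}\label{lem:crude}
There is $c>0$ such that $\Var D_n\leq n^{2-c}$ and $f(n)\leq\mu n+n^{1-c}$ for large $n$.
\end{lemma}

\begin{proof}
Let $\eps$ be much smaller than $b/d$, and put $r=n^{1-b}$ and $K=2n^\eps$. Consider broken paths from $0$ to $ne_1$ with edges in $\G_r$. Charge $1$ for each edge and $K(1+g)$ for a gap of length $g$. Let $T\leq K(1+n)$ be the minimal total charge. An optimal broken path stays in $B(n^3)$, and each maximal run of its edges follows a gap. So Lemma~\ref{lem:local} gives $D_n\leq T$ w.o.p. Conversely, by Lemmas~\ref{lem:local} and~\ref{lem:greedy}(ii), with probability $1-O(n^{-b})$ the geodesics from $q(0)$ to $q(ne_1)$ lie in $\G_r$, and then $T\leq D_n+2K(1+n^\eps)$. With~\eqref{eq:moments} and the Cauchy--Schwarz inequality we get
\[
\E(D_n-T)^2=O(n^{2-b/2+3\eps}).
\]

The Poincar\'e inequality for Poisson processes~\cite[Thm.~18.7]{LP} and Mecke's equation give
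\[
\Var T\leq\E\sum_{v\in\V}\big(T(\V\setminus\{v\})-T(\V)\big)^2 .
\]
Fix an optimal broken path. If a vertex $v$ is deleted, we may turn the at most two edges of this path at $v$ into gaps. So the sum is at most $4K^2\sum_e(1+|e|)^2$, where $e$ runs over the edges of the path and $|e|\leq2r$ is the length of $e$. By Lemma~\ref{lem:greedy}(i), $\E\sum_e(1+|e|)=O(Kn)$. Thus $\Var T=O(n^{2-b+3\eps})$, and $\Var D_n\leq n^{2-b/3}$ for large $n$.

Put $b'=b/(6d)$, and let $S$ be an $n^{1-b'}$-net of $\partial B(n)$ with $O(n^{b'(d-1)})$ points. With probability $1-O(n^{-b})$, a geodesic from $q(0)$ to $q(2ne_1)$ has only edges of length at most $2r$. Cut it just before it first leaves $B(n)$, and just after it last enters $B(2ne_1,n)$. By Lemma~\ref{lem:local}, with probability $1-O(n^{-b})$,
\[
D_{2n}\geq\min_{z\in S}D(0,z)+\min_{z\in S}D(2ne_1-z,2ne_1)-n^{1-b'+2\eps}.
\]
By rotation invariance, each minimum has mean at least $f(n)-(|S|\Var D_n)^{1/2}\geq f(n)-O(n^{1-b/12})$. The exceptional event contributes $O(n^{1-b/2+\eps})$ by~\eqref{eq:moments}. Hence $f(2n)\geq2f(n)-O(n^{1-b'/2})$. Dividing by $2n$ and summing over the scales $2^in$ gives $f(n)/n\leq\mu+O(n^{-b'/2})$.
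\end{proof}

In particular, $D_n/n\to\mu$ in $L^2$. We now define
\[
a=\inf\big\{\gamma>0: D_n\leq\mu n+n^\gamma\text{ w.o.p.}\big\}.
\]
Lemma~\ref{lem:local} shows that $a\leq1$.

\begin{proof}[Proof of Theorem~\ref{thm:exp}(a)]
For pairs of lattice points at distance between $n^{\eps/3}$ and $2Cn$, use the definition of $a$, invariance under isometries, and a union bound. Lemma~\ref{lem:local} takes care of closer pairs and of rounding to the lattice.
\end{proof}

The following lemma says that $a$ already describes deviations whose probability is not very small.

\begin{lemma}\label{lem:boot}
Let $\gamma,c>0$. If $\P(D_n>\mu n+n^\gamma)\leq n^{-c}$ for all large $n$, then $a\leq\gamma$.
\end{lemma}

\begin{proof}
Suppose that $\gamma<a$. Fix a small $\eta>0$ and then $\eps<\min\{\eta a/2,\gamma/3\}$. Put $k=\lceil n^\eta\rceil$, $m=n/k$ and $z_i=ime_1$. Let $E_i$ be the event that a path inside $B(z_i,C_1m)$ with at most $\mu m+m^\gamma$ edges joins $B(z_i,2m^\eps)$ to $B(z_{i+1},2m^\eps)$. For a large constant $C_1$, the hypothesis and Lemmas~\ref{lem:local} and~\ref{lem:greedy}(ii) give
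\[
\P(E_i^{\mathsf c})=O(m^{-c}+m^{-b}).
\]
So $k\P(E_i^{\mathsf c})\leq n^{-\eta}$ if $\eta$ is small. The events $E_0,\dots,E_{k-1}$ split into a bounded number of independent families. In each family, more than $\log n$ events fail with probability at most $n^{-\eta\log n}$. Hence, w.o.p., only $O(\log n)$ of the $E_i$ fail.

W.o.p., Lemma~\ref{lem:local} gives $D(z_i,z_{i+1})\leq\mu m+2m^\gamma$ whenever $E_i$ holds, and part (a) gives $D(z_i,z_{i+1})\leq\mu m+m^{a+\eps}$ for all $i<k$. Therefore, w.o.p.,
\[
D_n-\mu n\leq2km^\gamma+O(m^{a+\eps}\log n)=O\big(n^{\gamma+\eta}+n^{a-\eta a/2}\big).
\]
For $\eta<a-\gamma$, this contradicts the definition of $a$.
\end{proof}

By Lemma~\ref{lem:crude} and Chebyshev's inequality, the hypothesis of Lemma~\ref{lem:boot} holds for some $\gamma<1$. Thus $a<1$.

\begin{proof}[Proof of Theorem~\ref{thm:exp}(c) and (d), and of $a>0$]
Let $\gamma\in(a,1)$ and $0<\eps<\gamma-a$. Suppose that the cylinder
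\[
\big\{z: n/3\leq z_1\leq2n/3,\ |z^\perp|\leq n^{(1+\gamma)/2-\eps}\big\}
\]
contains a vertex $v$ with $R_v>n^\gamma$. On the events of Lemma~\ref{lem:local} and part (a), both vertices $q(v\pm n^\gamma e_1/2)$ lie in $B(v,R_v)$. They are thus at graph distance at most $2$, and
\[
D_n\leq\mu(n-n^\gamma)+O\big(n^{\gamma-2\eps}+n^{a+\eps}\big)\leq\mu n-1 .
\]
The number of such vertices $v$ is Poisson. By~\eqref{eq:nogain}, its mean is at most $n^\eps$ for all large $n$. Letting $\eps\to0$, we obtain
\[
\limsup_{r\to\infty}\frac{\log\P(R>r)}{\log r}\leq-\frac{d+1}{2\gamma}-\frac{d-1}2\qquad\text{for every }\gamma\in(a,1).
\]
By (G1), the left-hand side is at least $-\alpha'$. Letting $\gamma\downarrow a$ yields $a>0$ and (d). Part (c) is the contrapositive of Lemma~\ref{lem:boot} with $\gamma=a-\eps$ and $c=\eps$, where we may assume $\eps<a$.
\end{proof}

It remains to prove (b). The idea is that a path with a large gain cannot be likely, since a longer geodesic could otherwise make use of it.

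\begin{proof}[Proof of Theorem~\ref{thm:exp}(b)]
For $\gamma\in(a,1]$, consider the following statement.
\begin{quote}
$\mathsf L(\gamma)$: for every $\eps>0$, w.o.p., each path in $\G_{n^\gamma}$ from a vertex $u\in B(n)$ to a vertex $u'$ with $j\leq n$ edges satisfies $\mu|u-u'|\leq j+n^{\gamma+\eps}$.
\end{quote}
By a union bound, $B(n)$ may be replaced by $B(n^C)$ here. Lemma~\ref{lem:greedy}(i) gives $\mathsf L(1)$. We show that
\begin{equation}\label{eq:step}
\mathsf L(\gamma)\ \Longrightarrow\ \mathsf L(\gamma'),\qquad\text{where }\eta=(\gamma-a)/6\text{ and }\gamma'=\gamma(1-\eta/2).
\end{equation}
Iterating~\eqref{eq:step} produces exponents that decrease to $a$. Applying $\mathsf L(\gamma)$ at scale $Cn$, with $\gamma$ close to $a$, then proves (b).

Assume $\mathsf L(\gamma)$, let $\eps<\eta/10$, and put $g=n^{\gamma-\eta}$ and $W=n^{(1+\gamma)/2+2\eps}$. By a \emph{cylinder} we mean one of length $2n^{1+2\eps}$ and radius $W$, together with a unit vector $e$ along its axis. The \emph{gain} of a path from $u$ to $u'$ with $j$ edges is $\mu(u'-u)\cdot e-j$. Let $F$ be the event that a given cylinder contains a path with gain at least $g$. It is increasing, it depends only on the vertices located in the cylinder, and its probability is the same for all cylinders.

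We claim that $\P(F)\leq1/2$ for large $n$. Suppose that this fails along an unbounded set of $n$. Put $N=n^{1+4\eta}$, and place at least $n^\eta$ disjoint cylinders with $e=e_1$ along the middle third of the segment $[0,Ne_1]$. By independence, w.o.p.\ one of them contains a path with gain at least $g$. Join its endpoints to $0$ and $Ne_1$, using part (a) and Lemma~\ref{lem:local} at scale $N$. This gives, w.o.p.,
\[
D_N\leq\mu N-g+O\big(W^2/N+N^{a+\eps}\big).
\]
Here $W^2/N=n^{\gamma-4\eta+4\eps}$ and $N^{a+\eps}\leq n^{\gamma-2\eta+2\eps}$ are both $o(g)$. This contradicts~\eqref{eq:nogain} and proves the claim.

Consider the cylinders with centre $x$ and direction $e=(y-x)/|y-x|$, for distinct $x,y\in\Z^d\cap B(n^2)$. By the claim and the BK inequality, w.o.p.\ none of them contains more than $\log^2n$ vertex-disjoint paths with gain at least $g$.

Now let $\pi$ be a path in $\G_{n^{\gamma'}}$ from $u\in B(n)$ to $u'$ with $j\leq n$ edges. We may assume $\mu|u-u'|\geq j+n^{\gamma'}$. By $\mathsf L(\gamma)$ we have $|u-u'|=O(n^{1+\eps})$, and every vertex $v$ of $\pi$ satisfies
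\[
\mu\big(|u-v|+|v-u'|\big)\leq j+2n^{\gamma+\eps}\leq\mu|u-u'|+2n^{\gamma+\eps}.
\]
So $\pi$ stays within distance $O(n^{(1+\gamma)/2+\eps})$ of the segment $[u,u']$. It therefore lies in the cylinder given by the lattice points $x,y$ closest to $u,u'$, and its gain there is at least $\mu|u-u'|-j-O(1)$.

Cut $\pi$ into at most $2n^{\eta/2}$ consecutive pieces with at most $m=n^{1-\eta/2}$ edges each. Since $n^{\gamma'}=m^\gamma$, the statement $\mathsf L(\gamma)$ at scale $m$ bounds the gain of every piece by $m^{\gamma+\eps}$. The even-numbered pieces are vertex-disjoint, and so are the odd-numbered ones. Hence at most $2\log^2n$ pieces have gain at least $g$. Gains add up along $\pi$, so
\[
\mu|u-u'|-j\leq O(1)+2n^{\eta/2}g+2m^{\gamma+\eps}\log^2n\leq n^{\gamma'+2\eps},
\]
where we used $\gamma-\eta/2\leq\gamma'$. As $\eps$ was arbitrarily small, this proves~\eqref{eq:step} and completes the proof of Theorem~\ref{thm:exp}.
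\end{proof}

\end{document}
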